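\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title{On Boundedness of Stable Varieties in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundedness theorem of Hacon, McKernan and Xu does not extend to positive characteristic. Over an algebraically closed field of characteristic two, the stable varieties of dimension $n$ and volume one are unbounded for every $n\geq 3$. The dimension is optimal, as stable surfaces of fixed volume are bounded in every characteristic. Boundedness at fixed volume still fails if the varieties are required to be Cohen--Macaulay, or if they are required to have invertible canonical sheaf. Moreover, we construct families of stable varieties of fixed dimension and volume over projective spaces of any dimension, with each isomorphism class occurring finitely often, whose CM line bundle is trivial and whose high pluricanonical direct images have anti-ample determinant.

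Further, we determine when a smooth variety with a smooth irreducible conductor is the normalization of only finitely many stable varieties. All our examples are irreducible and non-normal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Stable varieties were introduced by Koll\'ar and Shepherd-Barron \cite{KSB} and by Alexeev in order to compactify the moduli of varieties of general type, as stable curves do in dimension one. The first requirement on such a theory is boundedness: once the dimension $n$ and the volume $K_X^n$ are fixed, the stable varieties should fit into finitely many algebraic families. For surfaces this was proved by Alexeev \cite{Alexeev} in 1994. In characteristic zero it was established in all dimensions by Hacon, McKernan and Xu \cite{HMX} (see Theorem \ref{thm:HMX}).

A second requirement is positivity. Koll\'ar \cite{KollarProj} reduced the projectivity of the moduli space to the nefness of the sheaves $\pi_*\omega^{[m]}_{\cX/T}$ for families $\pi\colon\cX\to T$ of stable varieties and sufficiently divisible $m$. In characteristic zero this nefness was proved by Fujino \cite{Fujino}, and Patakfalvi and Xu \cite{PX} then showed that the CM line bundle is ample on the moduli space.

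Much less is known in positive characteristic. Hacon and Kov\'acs \cite{HK} gave a proof of boundedness for stable surfaces which is independent of the base field (see Theorem \ref{thm:HK}), and Patakfalvi \cite{Patakfalvi} proved nefness of high pluricanonical direct images under $F$-purity assumptions on the fibers. On the other hand, Koll\'ar \cite{Kollar3} showed that flat families of stable threefolds do not give proper moduli spaces in any positive characteristic. His examples concern limits of one-parameter families. They leave open whether stable varieties of fixed volume are bounded in dimension at least three, and to our knowledge this has not been decided in any positive characteristic.

Meanwhile, it has been known for some time that characteristic two has a special kind of node, whose two branches are defined only over an inseparable extension. Such nodes occur in the work of Reid \cite{Reid} and Tanaka \cite{Tanaka} on non-normal surfaces. Posva \cite{Posva} studied them systematically and showed how to produce them by gluing the normalization along a purely inseparable double cover. His gluing theory is the earlier work closest to ours. Our starting point is that a curve has only one purely inseparable quotient of degree two, whereas a variety of higher dimension has an unbounded collection of them, and the volume does not see which one is used.

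In this article, we answer the boundedness question in the negative in characteristic two. In Section \ref{sec:prelim} we recall the definitions and the gluing construction. In Section \ref{sec:unbounded} we show that for \emph{every} smooth projective variety $Y$ of dimension $n\geq3$ and every smooth irreducible divisor $D$ with $K_Y+D$ ample, the stable varieties with normalization $Y$ and conductor $D$ are unbounded (Theorem \ref{thm:unbounded}). In particular the stable $n$-folds of volume one are unbounded (Corollary \ref{cor:volumeone}). In Section \ref{sec:families} we construct unbounded examples with invertible canonical sheaf which move in complete families, and deduce that the theorems of Fujino and of Patakfalvi--Xu fail as well (Theorem \ref{thm:families}). In Section \ref{sec:counting} we show that, for a fixed pair $(Y,D)$, unboundedness occurs only in characteristic two and dimension at least three (Theorem \ref{thm:counting}). We do not settle boundedness for normal stable varieties, nor in odd characteristic.

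\subsection{Conventions and Notations}\label{conventions}

The field $k$ is algebraically closed. A variety is an integral separated scheme of finite type over $k$; following common usage, a \emph{stable} variety is allowed to be reducible. A \textbf{smooth pair} $(Y,D)$ consists of a smooth projective variety $Y$ and a smooth irreducible divisor $D\subset Y$.

Let $k$ have characteristic two and let $Z$ be a smooth variety. We write $Z'$ for the topological space of $Z$ with the sheaf of squares $\cO_{Z'}=\{\varphi^2\}\subset\cO_Z$. This is the Frobenius twist of $Z$. If $t_1,\dots,t_d$ are local coordinates, that is, if the $dt_i$ form a basis of $\Omega_Z$, then the square-free monomials in the $t_i$ form a basis of $\cO_Z$ over $\cO_{Z'}$. For a line bundle $L$ on $Z$, the squares of local sections form a line bundle $L'\subset L^{2}$ on $Z'$. Squaring identifies $(Z,L)$ with $(Z',L')$ as abstract schemes with a line bundle. Hence, for $Z$ projective, $\chi(Z',L')=\chi(Z,L)$, and $L'$ is ample if $L$ is. We omit direct images along homeomorphisms from the notation.

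\section{Preliminaries on Stable Varieties and Inseparable Nodes}\label{sec:prelim}

We first recall the standard definitions, for which we refer to \cite{KollarBook}, 1.41 and Chapter 5. They make sense in every characteristic.

\begin{definition}[Demi-normal scheme]
A \textbf{node} is a local ring $S/(q)$, where $(S,\fm)$ is regular of dimension two, $q\in\fm^2$, and the class of $q$ in $\fm^2/\fm^3$ is not a scalar multiple of a square. A reduced equidimensional scheme of finite type over $k$ is \textbf{demi-normal} if it satisfies Serre's condition $S_2$ and its local rings in codimension one are regular or nodes.
\end{definition}

Let $X$ be demi-normal with normalization $\nu\colon Y\to X$. The conductor ideal defines a reduced divisor $D\subset Y$, and we call the pair $(Y,D)$ the normalization of $X$. At a node, the conductor ideal is the maximal ideal, and $\nu_*\cO_Y/\cO_X$ has length one. The dualizing sheaf $\omega_X$ is invertible in codimension one, and $\omega_X^{[m]}$ denotes the $S_2$-hull of its $m$-th tensor power.

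\begin{definition}[Stable variety]
A \textbf{stable variety} is a connected projective demi-normal scheme $X$ such that $\omega_X^{[m]}$ is an ample line bundle for some $m>0$ and the normalization $(Y,D)$ is log canonical. If $n=\dim X$, its \textbf{volume} is $K_X^n=(K_Y+D)^n$.
\end{definition}

\begin{definition}[Boundedness]
A set of projective $k$-schemes is \textbf{bounded} if there is a projective morphism of schemes of finite type over $k$ such that every member of the set is isomorphic to one of its closed fibers.
\end{definition}

\begin{remark}\label{rem:chi}
On a bounded set, $\chi(\cO_X)$ takes only finitely many values. Indeed, by generic flatness and noetherian induction we may assume that the morphism is flat.
\end{remark}

The two known boundedness theorems read as follows, in the case without boundary.

\begin{theorem}[Hacon--McKernan--Xu \cite{HMX}]\label{thm:HMX}
For fixed $n$ and $v$, the complex stable varieties of dimension $n$ and volume $v$ are bounded.
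\end{theorem}

\begin{theorem}[Alexeev \cite{Alexeev}, Hacon--Kov\'acs \cite{HK}]\label{thm:HK}
For fixed $v$ and $k$ of any characteristic, the stable surfaces over $k$ of volume $v$ are bounded.
\end{theorem}

From now until the end of Section \ref{sec:families}, the characteristic of $k$ is two.

\begin{definition}[Pinching]
Let $(Y,D)$ be a smooth pair with $d=\dim D\geq1$. A \textbf{pinching algebra} is a coherent $\cO_{D'}$-subalgebra $A\subset\cO_D$ of rank $2^{d-1}$ such that $\cO_D/A$ is torsion free over $\cO_{D'}$. The \textbf{pinching} of $Y$ along $A$ is the scheme $X_A$ with the topological space of $Y$ and the structure sheaf
\[
\cO_{X_A}=\{\varphi\in\cO_Y \ :\ \varphi|_D\in A\}.
\]
\end{definition}

This sheaf is a coherent $\cO_{Y'}$-subalgebra of $\cO_Y$. So $X_A$ is a projective variety, and we have finite homeomorphisms
\[
Y\xrightarrow{\ \nu\ }X_A\xrightarrow{\ \rho\ }Y'.
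\]
The construction is an instance of Ferrand's pinching \cite{Ferrand}. The first two parts of the next proposition are a special case of the gluing theory of \cite{Posva}. We include the short proof.

\begin{proposition}\label{prop:pinching}
Let $X=X_A$ and $L=\omega_Y(D)$.
\begin{enumerate}
\item $X$ is demi-normal, with normalization $(Y,D)$.
\item $\omega_X^{[2]}\cong\rho^*L'$. In particular, if $L$ is ample, then $X$ is a stable variety of volume $(K_Y+D)^{\dim Y}$.
\item $X$ is Cohen--Macaulay if and only if $\cO_D/A$ is locally free over $\cO_{D'}$.
\item $\chi(\cO_X)=\chi(\cO_Y)-\chi(\cO_D)+\chi(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Q=\cO_D/A$. We have an exact sequence of $\cO_{Y'}$-modules
\[
0\to\cO_X\to\cO_Y\to Q\to0,
\]
which gives (4). The finite morphism $\nu$ is an isomorphism outside $D$, so it is the normalization.

Let $z\in D$ be a point of codimension $c$ in $Y$. Depths may be computed over $\cO_{Y',z}$. We have $\depth\cO_{Y,z}=c$, while $Q_z\neq0$ has depth at most $c-1$. Hence
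\[
\depth\cO_{X,z}=\depth Q_z+1 .
\]
If $c\geq2$, then $\depth Q_z\geq1$ because $Q$ is torsion free on $D'$. Thus $X$ is $S_2$. Moreover, $X$ is Cohen--Macaulay if and only if $Q$ is a maximal Cohen--Macaulay module on the smooth variety $D'$. This proves (3).

Now let $\xi$ be the generic point of $D$, let $R=\cO_{Y,\xi}$ with uniformizer $y$, and let $K=k(D)$. The ring $K_0=A_\xi$ is a field with $K^2\subset K_0\subset K$, and $[K:K_0]=2$ since $[K:K^2]=2^d$. The ring $\cO_{X,\xi}$ is the preimage of $K_0$ in $R$. Its maximal ideal is $\fm=yR$, which is also the conductor. Choose $u\in R$ whose residue $\bar u$ is not in $K_0$, and put $x=uy$. For every $i\geq1$ the space $\fm^i/\fm^{i+1}=y^iR/y^{i+1}R$ has dimension two over $K_0$, and $x,y$ generate $\fm$. So $\cO_{X,\xi}$ is the quotient of a regular local ring of dimension two by one equation, whose leading form is
\[
x^2-\bar u^2y^2 .
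\]
This form is irreducible over $K_0$, because the only square root of $\bar u^2$ in $K$ is $\bar u$. Hence $\cO_{X,\xi}$ is a node, and (1) follows.

For (2), regard both sheaves as subsheaves of the constant sheaf of rational bicanonical forms. If $e$ is a local generator of $L$, then $\rho^*L'=\cO_X\cdot e^2$. Both sheaves are $S_2$ and they agree outside $D$, so it is enough to compare them at $\xi$. Let $\eta$ generate $\omega_{X,\xi}$. By duality for $\nu$,
\[
\omega_{Y,\xi}=\Hom_{\cO_{X,\xi}}(R,\omega_{X,\xi})=yR\cdot\eta .
\]
Thus $\eta=we$ for a unit $w$ of $R$. Then $\eta^2=w^2e^2$, and $w^2$ is a unit of $\cO_{Y',\xi}\subset\cO_{X,\xi}$. This proves the isomorphism. If $L$ is ample, then so is $\rho^*L'$. As a smooth pair is log canonical, $X$ is then stable.
\end{proof}

\begin{remark}
The local model is $k[u^2,uy,y]\subset k[u,y]$, that is, the Whitney umbrella $x^2=ty^2$ in characteristic two. It is the limit for $s\to0$ of the surfaces $x^2+sxy=ty^2$, which have ordinary normal crossings for $s\neq 0$.
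\end{remark}

\section{Unboundedness of Stable Varieties in Characteristic Two}\label{sec:unbounded}

In this section, we pinch one smooth pair along a sequence of algebras of growing degree. We then draw consequences for pluricanonical embeddings and for lifting to characteristic zero.

\subsection{Pinchings of Large Degree}

\begin{theorem}\label{thm:unbounded}
Let $(Y,D)$ be a smooth pair of dimension $n\geq3$ with $K_Y+D$ ample. There are stable varieties $X_a$, $a\geq1$, with normalization $(Y,D)$ and $\omega_{X_a}^{[2]}$ invertible, such that
\[
|\chi(\cO_{X_a})|\to\infty\qquad\text{as }a\to\infty .
\]
They all have volume $(K_Y+D)^n$, and no infinite subset of them is bounded. If $n=3$, they can be taken Cohen--Macaulay.
\end{theorem}

The pinching algebras are provided by the following lemma.

\begin{lemma}\label{lem:algebras}
Let $D$ be a smooth projective variety of dimension $d\geq2$ and let $N$ be a very ample line bundle on $D$. There is an $\cO_{D'}$-subalgebra $A\subset\cO_D$ with torsion free quotient such that, as an $\cO_{D'}$-module,
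\[
A\cong\bigoplus_{I\subset\{1,\dots,d-1\}}(N')^{-|I|}.
\]
If $d=2$, it can be chosen with $\cO_D/A$ locally free.
\end{lemma}

\begin{proof}
Write a section $f\in H^0(D,N^2)$ locally as $f_e\,e^2$, where $e$ generates $N$. Changing $e$ multiplies $f_e$ by the square of a unit. Hence $f$ defines both an $\cO_{D'}$-linear map
\[
(N')^{-1}\to\cO_D,\qquad e^{-2}\mapsto f_e,
\]
and a section $df=df_e\otimes e^2$ of $\Omega_D\otimes N^2$. As $N^2$ is very ample, the linear map $f\mapsto df(z)$ is surjective for every closed point $z$.

Among $d\times(d-1)$ matrices, those of rank less than $d-1$ have codimension two. So the set of tuples $(z,f_1,\dots,f_{d-1})$ for which the $df_i(z)$ are dependent has codimension two in $D\times H^0(D,N^2)^{d-1}$. It follows that for general $f_1,\dots,f_{d-1}$ the $df_i$ are independent on an open set $U\subset D$ whose complement has codimension at least two.

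The products $\prod_{i\in I}f_i$ define a map
\[
\bigoplus_{I\subset\{1,\dots,d-1\}}(N')^{-|I|}\longrightarrow\cO_D .
\]
Near a point of $U$ the functions $(f_i)_e$ are part of a system of coordinates, so their square-free monomials are part of an $\cO_{D'}$-basis of $\cO_D$. Thus the map is injective, with cokernel locally free on $U$. Its image $A$ is a subalgebra, since $(f_i)_e^2\in\cO_{D'}$.

Suppose a local section $\varphi$ of $\cO_D$ is torsion modulo $A$. Then $\varphi|_U$ lies in $A$. As $A$ is locally free and $D'$ is smooth, $\varphi|_U$ extends across the complement of $U$ to a section of $A$, which must be $\varphi$. Hence $\cO_D/A$ is torsion free.

Finally let $d=2$, so that there is a single section $f$. The sheaf $B=\cO_D/\cO_{D'}$ is locally free of rank three. In coordinates $t_1,t_2$ centered at a closed point, its fiber has the basis $t_1,t_2,t_1t_2$. Products of two sections of $N$ span all jets of order two, so the sections of $B\otimes N'$ given by the various $f$ generate this bundle. Since its rank exceeds $\dim D$, the section given by a general $f$ vanishes nowhere. Then $\cO_D/A=B/(N')^{-1}$ is locally free.
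\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
Let $d=n-1\geq2$ and fix a very ample line bundle $H$ on $D$. Applying Lemma \ref{lem:algebras} to $N=H^a$ gives a pinching algebra $A_a$. Put $X_a=X_{A_a}$. By Proposition \ref{prop:pinching}, this is a stable variety with the stated normalization and volume, $\omega_{X_a}^{[2]}$ is invertible, and for $n=3$ it can be taken Cohen--Macaulay. Moreover,
\begin{equation}\label{eq:chi}
\chi(\cO_{X_a})=\chi(\cO_Y)+\sum_{j=1}^{d-1}\binom{d-1}{j}\chi(D,H^{-aj}).
\end{equation}
This is a polynomial in $a$ in which the coefficient of $a^d$ is
\[
(-1)^d\,\frac{(H^d)}{d!}\sum_{j=1}^{d-1}\binom{d-1}{j}j^d\neq0 .
\]
Hence $|\chi(\cO_{X_a})|\to\infty$, and Remark \ref{rem:chi} concludes the proof.
\end{proof}

\begin{corollary}\label{cor:volumeone}
Let $n\geq3$.
\begin{enumerate}
\item The stable varieties of dimension $n$ and volume one are unbounded, even among those whose normalization is $\PP^n$.
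\item For some $v$, the Cohen--Macaulay stable varieties of dimension $n$ and volume $v$ are unbounded. For $n=3$ one can take $v=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $Y=\PP^n$ and $D$ a smooth hypersurface of degree $n+2$, so that $\omega_Y(D)=\cO(1)$. This gives (1), and also (2) for $n=3$. For $n>3$, multiply the Cohen--Macaulay threefolds by $Z=C^{n-3}$, where $C$ is a smooth projective curve of genus two. The product $X_A\times Z$ is the pinching of $(Y\times Z,D\times Z)$ along $A\boxtimes\cO_Z$. So it is stable and Cohen--Macaulay, of volume independent of $A$, and its Euler characteristic is $\pm\chi(\cO_{X_A})$.
\end{proof}

\begin{remark}
For a smooth quintic surface $D\subset\PP^3$ and $H=\cO_D(1)$, formula \eqref{eq:chi} and Riemann--Roch give
\[
K_{X_a}^3=1,\qquad \chi(\cO_{X_a})=6+\frac{5a(a+1)}{2}.
\]
By Theorem \ref{thm:HK}, there is no such sequence in dimension two.
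\end{remark}

\subsection{Pluricanonical Embeddings and Lifts to Characteristic Zero}

In characteristic zero there is an integer $m$, depending only on the dimension and the volume, for which $\omega_X^{[m]}$ is very ample. In our examples the Cartier index is at most two, and still there is no such integer.

\begin{corollary}
Let $X_a$ be as in Theorem \ref{thm:unbounded}. For each $m>0$, the sheaf $\omega_{X_a}^{[m]}$ is a very ample line bundle for only finitely many $a$.
\end{corollary}

\begin{proof}
If it is very ample, it embeds $X_a$ as a nondegenerate integral subvariety of degree $\delta=m^n(K_Y+D)^n$ in a projective space, whose dimension is then at most $\delta+n-1$. The integral subvarieties of given dimension and degree in a given projective space are bounded (\cite{Grothendieck}, Section 2). Now apply Theorem \ref{thm:unbounded}.
\end{proof}

\begin{definition}[Stable lift]
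A \textbf{stable lift} of a stable variety $X$ is a flat projective scheme over a discrete valuation ring of characteristic zero with residue field $k$, whose special fiber is $X$ and whose geometric generic fiber is a stable variety of the same volume.
\end{definition}

\begin{corollary}
Only finitely many of the $X_a$ have a stable lift.
\end{corollary}

\begin{proof}
The geometric generic fiber of a stable lift has the same volume and Euler characteristic as $X_a$. It is defined over a countable algebraically closed field, which we embed in $\mathbb C$. By Theorem \ref{thm:HMX} and Remark \ref{rem:chi}, its Euler characteristic lies in a finite set independent of $a$.
\end{proof}

\begin{remark}
For $Y=\PP^n$ the normalization $(Y,D)$ lifts to the Witt vectors. So the obstruction lies entirely in the gluing.
\end{remark}

\section{Complete Families of Stable Varieties in Characteristic Two}\label{sec:families}

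In this section, we let the pinching algebra vary over a projective base. There are several notions of a family of stable varieties, which differ in the base change properties required of the sheaves $\omega^{[m]}_{\cX/T}$. To make the result independent of this choice, we use special algebras for which $\omega_{\cX/T}$ is itself invertible and compatible with passing to fibers.

Fix a smooth projective curve $C$ of genus at least two, a point $c\in C$ and an integer $n\geq3$. Let $Y=C^n$, and let $D\subset Y$ be the divisor on which the third coordinate equals $c$. Then $K_Y+D$ is ample.

\begin{theorem}\label{thm:families}
For every $r\geq1$ there is a flat projective morphism $\pi\colon\cX\to T=\PP^r$ with the following properties.
\begin{enumerate}
\item Every closed fiber $X_s$ is a stable variety with normalization $(Y,D)$. The sheaf $\omega_{\cX/T}$ is invertible and restricts to $\omega_{X_s}$.
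\item Each isomorphism class occurs for only finitely many $s\in T(k)$.
\item For all sufficiently large $m$, the sheaf $\pi_*\omega_{\cX/T}^m$ is locally free and its determinant is anti-ample. In particular, its restriction to any curve in $T$ is not nef.
\item The CM line bundle of $\pi$ is trivial.
\end{enumerate}
Moreover, $|\chi(\cO_{X_s})|$ can be made arbitrarily large. Hence the stable varieties of dimension $n$ and volume $(K_Y+D)^n$ with invertible canonical sheaf are unbounded.
\end{theorem}

We first describe the construction for $n=3$. Here $D=C\times C$ and $D'=C'\times C'$, with projections $p_1,p_2$. The quotient $\Theta=\cO_C/\cO_{C'}$ is a line bundle on $C'$, generated locally by the class of any coordinate. Put $\Theta_i=p_i^*\Theta$. Let $t_1,t_2$ be local coordinates on the two factors. The $\cO_{D'}$-submodule $E\subset\cO_D$ with local basis $1,t_1,t_2$ is the one generated by the functions coming from the two factors, so it is globally defined. We have
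\[
E/\cO_{D'}=\Theta_1\oplus\Theta_2 .
\]

Let $T$ be a smooth variety. A subscript $T$ denotes the product with $T$, or the pullback to this product; thus $D'_T=D'\times T$. Suppose we are given a line bundle $\cM$ on $D'_T$ and sections
\[
g\in H^0(D'_T,\Theta_1\otimes\cM),\qquad h\in H^0(D'_T,\Theta_2\otimes\cM)
\]
whose common zero locus has finite fibers over $T$. Let $\cA\subset E_T$ be the preimage of the image of $(g,h)\colon\cM^{-1}\to(\Theta_1\oplus\Theta_2)_T$. After trivializing the line bundles, $\cA$ has the $\cO_{D'_T}$-basis
\[
1,\qquad f=gt_1+ht_2 .
\]
It is a subalgebra of $\cO_{D_T}$, since $f^2=g^2t_1^2+h^2t_2^2\in\cO_{D'_T}$. Let $\cX$ be the finite $Y'_T$-scheme with
\[
\cO_\cX=\{\varphi\in\cO_{Y_T}\ :\ \varphi|_{D_T}\in\cA\}.
\]

\begin{lemma}\label{lem:family}
The morphism $\cX\to T$ is flat. For $s\in T(k)$, the restriction $A_s$ of $\cA$ is a pinching algebra, and $X_s=X_{A_s}$. The sheaf $\omega_{\cX/T}$ is invertible, restricts to $\omega_{X_s}$ on each closed fiber, and pulls back to $\omega_Y(D)_T$ on $Y_T$.
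\end{lemma}

\begin{proof}
The quotient $\cQ=\cO_{D_T}/\cA$ is locally the direct sum of the free module generated by $t_1t_2$ and the cokernel of $(g,h)\colon\cO_{D'_T}\to\cO_{D'_T}^2$. At their common zeros $g,h$ form a regular sequence, both on $D'_T$ and on each fiber over $T$. By the Koszul complex, the cokernel is isomorphic to the ideal $(g,h)$. So $\cQ$ and its restrictions to the fibers are torsion free. The map $(g,h)$ is injective on every fiber, so $\cQ$ is flat over $T$. Hence $A_s\subset\cO_D$ is a pinching algebra, and $\cO_\cX=\ker(\cO_{Y_T}\to\cQ)$ is flat over $T$ with fibers $\cO_{X_{A_s}}$.

By duality for the finite morphism $\cX\to Y'_T$,
\[
\omega_{\cX/T}=\mathcal Hom_{\cO_{Y'_T}}(\cO_\cX,\omega_{Y'_T/T}).
\]
The remaining statements are clear outside $D_T$. We work near a point of $D_T$ and trivialize $\omega_{Y'_T/T}$ there. Let $y$ be a coordinate on the third factor which vanishes at $c$. Using the bases of square-free monomials, let
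\[
\lambda\colon\cO_{Y_T}\to\cO_{Y'_T},\qquad \mu\colon\cO_{D_T}\to\cO_{D'_T}
\]
be the coefficient of $t_1t_2y$ and the coefficient of $t_1t_2$, respectively. The pairings $\lambda(\varphi\psi)$ and $\mu(\varphi\psi)$ are perfect, as each monomial is dual to the complementary one. In particular, $\lambda$ generates $\omega_{Y_T/T}$. Extending $\lambda$ to rational functions, we can identify $\omega_{\cX/T}$ with the module of rational functions $\psi$ on $Y_T$ such that
\[
\lambda(\psi\,\cO_\cX)\subset\cO_{Y'_T}.
\]

Since $y\cO_{Y_T}\subset\cO_\cX$, any such $\psi$ has the form $\varphi/y$ with $\varphi\in\cO_{Y_T}$. For any $\alpha\in\cO_{Y_T}$ we have $\lambda(\alpha/y)=y^{-2}\lambda(\alpha y)$, and $\lambda(\alpha y)$ is the coefficient of $t_1t_2$ in $\alpha$. As $y^2$ is the equation of $D'_T$ in $Y'_T$, the function $\lambda(\alpha/y)$ is regular if and only if $\mu(\alpha|_{D_T})=0$. Therefore $\varphi/y$ lies in $\omega_{\cX/T}$ if and only if $\varphi|_{D_T}$ lies in the orthogonal complement $\cA^\perp$ of $\cA$ for the pairing given by $\mu$.

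Now $\cA$ is a subalgebra on which $\mu$ vanishes, so $\cA\subset\cA^\perp$. Both modules have rank two and $\cQ$ is torsion free, so $\cA=\cA^\perp$. We conclude that
\[
\omega_{\cX/T}=\cO_\cX\cdot y^{-1}\lambda .
\]
The same computation, with $T$ replaced by a point, shows that $y^{-1}\lambda$ generates $\omega_{X_s}$. It also generates $\omega_Y(D)_T$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}]
We proceed in four steps.

\emph{Step 1: The family.} First let $n=3$. Choose a line bundle $P$ on $C'$ and a subspace $W\subset H^0(C',P)$ of dimension $r+1$. Let $T=\PP^r$ be the space of lines in $W$, with its tautological section $w$ of $P\boxtimes\cO_T(1)$. Choose a line bundle $M_0$ on $D'$ such that
\[
\Theta_1\otimes M_0\otimes p_2^*P\qquad\text{and}\qquad\Theta_2\otimes M_0\otimes p_1^*P
\]
are very ample. Choose sections $g_0$ and $h_0$ of these two bundles whose zero loci $G_1$ and $G_2$ are distinct smooth irreducible curves. Put
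\[
M=M_0\otimes p_1^*P\otimes p_2^*P,\quad \cM=M\boxtimes\cO_T(1),\quad g=g_0\cdot p_1^*w,\quad h=h_0\cdot p_2^*w .
\]
For every $s$, the divisor of $g_s$ consists of $G_1$ and fibers of $p_1$, and that of $h_s$ consists of $G_2$ and fibers of $p_2$. The curves $G_i$ are ample, so they are not fibers. Thus $g_s$ and $h_s$ have finitely many common zeros. Lemma \ref{lem:family} and Proposition \ref{prop:pinching} give a family satisfying (1).

We have $\chi(A_s)=\chi(\cO_{D'})+\chi(M^{-1})$, and hence
\[
\chi(\cO_{X_s})=\chi(\cO_Y)+\chi(D',M^{-1}).
\]
This tends to infinity when $M_0$ runs through the powers of an ample line bundle.

For $n>3$, we take the product of this family with $C^{n-3}$. This preserves (1) and multiplies the Euler characteristic by a nonzero constant. In all cases we have a finite birational morphism $\nu\colon Y_T\to\cX$, which is the normalization on every fiber, with $\nu^*\omega_{\cX/T}=\omega_Y(D)_T$.

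\emph{Step 2: Variation.} The subsheaf $\cO_{X_s}\subset\cO_Y$ determines $A_s$, hence the rational section $g_s/h_s$ of $\Theta_1\otimes\Theta_2^{-1}$, and hence its divisor
\[
G_1-G_2+p_1^*\operatorname{div}(w_s)-p_2^*\operatorname{div}(w_s).
\]
This divisor determines $s$. So the map
\begin{equation}\label{eq:injective}
s\longmapsto(\cO_{X_s}\subset\cO_Y)
\end{equation}
is injective. An isomorphism between two fibers lifts to an automorphism of $Y$ which carries one subsheaf to the other. The group $\Aut(Y)$ is finite, because $K_Y$ is ample and $H^0(Y,T_Y)=0$. This proves (2).

\emph{Step 3: The direct images.} For all sufficiently large $m$, the line bundle $\omega_{\cX/T}^m$ is very ample and has no higher cohomology on every fiber. Then $\cV_m=\pi_*\omega_{\cX/T}^m$ is locally free with fibers $H^0(X_s,\omega_{X_s}^m)$. Pullback along $\nu$ gives a map
\[
\cV_m\to H^0(Y,\omega_Y(D)^m)\otimes_k\cO_T
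\]
which is injective on every fiber. So $\cV_m$ is the pullback of the tautological subbundle along a morphism $\gamma$ from $T$ to a Grassmannian.

By very ampleness, the local rings of $X_s$ are localizations of rings generated by ratios of elements of $H^0(X_s,\omega_{X_s}^m)$. Hence $\gamma(s)$ determines the subsheaf $\cO_{X_s}\subset\cO_Y$. As \eqref{eq:injective} is injective, $\gamma$ is injective on closed points, and so it is finite. The determinant of the tautological subbundle is anti-ample, and (3) follows.

\emph{Step 4: The CM line bundle.} For a family polarized by $\omega_{\cX/T}$, the first Chern class of the CM line bundle is a positive multiple of $\pi_*\big(c_1(\omega_{\cX/T})^{n+1}\big)$; see \cite{PX}. By the projection formula for $\nu$, this class is the pushforward to $T$ of $c_1(\omega_Y(D)_T)^{n+1}$. The latter is pulled back from $Y$, which has dimension $n$, so it vanishes. Since $T$ is a projective space, (4) follows.
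\end{proof}

\begin{remark}
In characteristic zero, property (3) is excluded by \cite{Fujino}, and properties (2) and (4) together are excluded by \cite{PX}. There is no conflict with \cite{Patakfalvi}, since the singularity $x^2=ty^2$ is not $F$-pure in characteristic two. Note also that $r$ is arbitrary, so stable $n$-folds of one fixed volume depend on arbitrarily many moduli.
\end{remark}

\section{Counting Stable Varieties with a Given Normalization}\label{sec:counting}

Lastly, we let $k$ have any characteristic, and show that the hypotheses on the characteristic and the dimension in Theorem \ref{thm:unbounded} cannot be weakened. The finiteness half of the next theorem is Koll\'ar's description of a demi-normal scheme by an involution of the conductor (\cite{KollarBook}, Chapter 5).

\begin{theorem}\label{thm:counting}
Let $(Y,D)$ be a smooth pair of dimension $n\geq2$ with $K_Y+D$ ample. The set of isomorphism classes of stable varieties with normalization $(Y,D)$ is finite if $\operatorname{char}k\neq2$ or $n=2$. In all other cases it is unbounded.
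\end{theorem}

\begin{proof}
The second statement is Theorem \ref{thm:unbounded}. For the first, let $X$ be stable with normalization $(Y,D)$, and put $K=k(D)$. The only non-normal point of codimension one in $X$ is the image $\xi$ of the generic point of $D$. As it is a node, its residue field $K_0$ has index two in $K$, and $\cO_{X,\xi}$ is the preimage of $K_0$ in $\cO_{Y,D}$.

The sheaves $\omega_X^{[m]}$ are $S_2$. So $H^0(X,\omega_X^{[m]})$ consists of the sections of $\omega_Y(D)^m$ which lie in $\omega_{X,\xi}^{m}$, a condition depending only on $K_0$. Thus $K_0$ determines
\[
X=\Proj\bigoplus_{m\geq0}H^0(X,\omega_X^{[m]}),
\]
and it remains to count the possible subfields $K_0$.

If $K/K_0$ is separable, then $K_0$ is the fixed field of a birational involution of $D$. The divisor $K_D=(K_Y+D)|_D$ is ample, so this involution is an automorphism. A smooth projective variety of general type has only finitely many automorphisms, in any characteristic \cite{MDLM}. Hence there are finitely many such $K_0$.

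If $K/K_0$ is inseparable, then $\operatorname{char}k=2$ and $K^2\subset K_0$. For $n=2$ we have $[K:K^2]=2$, which leaves only $K_0=K^2$.
\end{proof}

\end{document}
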